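\documentclass{article}
\usepackage{times}
\usepackage{amssymb,amsmath,amsthm}

\def\A{\mathfrak A}
\def\Al{\mathfrak A_{\rm loc}}
\def\MM{\mathfrak M}
\def\NN{\mathfrak N}
\def\HH{\mathcal H}
\def\K{\mathcal K}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\e{\mathrm e}
\def\dd{\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{\Large\textbf{Absolutely continuous spectrum and return to equilibrium for the Heisenberg spin chain}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Liouvillean $L$ of the infinite spin-$\frac12$ XXZ chain, at any nonzero temperature and in any longitudinal magnetic field. For anisotropy $|\Delta|\le1$, which includes the isotropic Heisenberg ferromagnet and antiferromagnet, we prove that $L$ is purely absolutely continuous apart from the simple eigenvalue $0$. The chain is therefore mixing and returns to equilibrium. For $|\Delta|>1$ we exclude singular continuous spectrum. The main tool is commutation with the boost operator.
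\end{abstract}

%------------------------------------------------------------
\section{Introduction}
%------------------------------------------------------------

An infinite quantum system in equilibrium is described by a $C^*$-algebra $\A$, a group of automorphisms $\{\tau_t\}_{t\in\R}$ and a KMS state $\omega$ (see \cite[Sec.~5.3]{BR}). In the GNS representation $(\HH,\Omega)$ of $\omega$, the dynamics is generated by a selfadjoint operator $L$, the \emph{Liouvillean}:
$$
\e^{itL}a\Omega=\tau_t(a)\Omega,\qquad a\in\A.
$$
The system is \emph{ergodic} if $\ker(L)=\C\Omega$. It is \emph{mixing} if $\omega(a\tau_t(b))\to\omega(a)\omega(b)$ as $|t|\to\infty$, and it \emph{returns to equilibrium} if every state given by a density matrix in $\HH$ converges to $\omega$ under the dynamics. Write $\HH_{\rm p}(L)$, $\HH_{\rm sc}(L)$ and $\HH_{\rm ac}(L)$ for the pure point, singular continuous and absolutely continuous subspaces, and $\HH_{\rm s}(L)$ for the sum of the first two. All three properties hold as soon as $\HH_{\rm s}(L)=\C\Omega$.

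The problem of verifying these properties for concrete systems goes back to Robinson \cite{Rob}; see \cite{JPT} for a recent account. For the XY chain, which reduces to free fermions, it was treated in \cite{AB,A84,HR}. The basic interacting example is the Heisenberg chain
\begin{equation}\label{XXZ}
H=\tfrac12\sum_{x\in\Z}\big(X_xX_{x+1}+Y_xY_{x+1}+\Delta Z_xZ_{x+1}\big)+\lambda\sum_{x\in\Z}Z_x,
\end{equation}
where $X,Y,Z$ are the Pauli matrices. As far as we know, even the ergodicity of this chain has remained open for every $\Delta\ne0$ and every temperature, infinite temperature included.

We prove here that $\HH_{\rm s}(L)=\C\Omega$ for $|\Delta|\le1$, for all $\lambda$ and all nonzero temperatures. The starting point is an idea of M\u antoiu and Tiedra de Aldecoa \cite{MT} about convolution operators. They observe that multiplication by a real character is a derivation, and that when the successive commutators of the operator with this derivation commute with each other, the singular subspace is trapped in their kernels. We apply this to the real character $x\mapsto x$ of $\Z$, used as a weight for the energy density. The first commutator is then the energy current, which is conserved. Two further arguments are needed. One compensates for the fact that the derivation does not preserve the thermal state. The other computes the common kernel of all the iterated commutators, by summing them into an analytic family of maps which joins the identity to the lattice translation.

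The results are stated in Section \ref{sec_result} and proved in Section \ref{sec_proof}. The Bethe ansatz is not used. Section \ref{sec_ex} treats some other chains.

The closest general result is the ergodic theorem of Doyon \cite{Doy} and Ampelogiannis and Doyon \cite{AD}. It concerns averages along space-time rays of almost every velocity, and leaves out the time evolution itself, which is the ray of velocity zero. The idea that boosts can turn clustering in space into clustering in time is due to Narnhofer and Thirring \cite{NT} for Galilei invariant fermions; see \cite{JNW} for relativistic fields, and \cite{Tie} for abstract commutator criteria for mixing. The lattice boost and the conserved quantities it generates come from \cite{Tet,SW,Tha}; see also \cite{Lus} and the recent paper \cite{Hok}. The maps of Section \ref{sec_stair} describe the adjoint action of the transfer matrix on local observables, which was studied as a power series in \cite{BJMST}.

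%------------------------------------------------------------
\section{The main result}\label{sec_result}
%------------------------------------------------------------

Our reference for quantum spin systems is \cite[Sec.~6.2]{BR}.

\subsection{Statement of the main result}

Let $\A$ be the quasi-local algebra of a chain with one-site algebra $M_d(\C)$. We write $\A_I$ for the observables supported in $I\subset\Z$, and set $\A_r:=\A_{[-r,r]}$ and $\Al:=\bigcup_r\A_r$. The shift to the right is denoted by $T$, and $a_x:=T^x(a)$. For $q\in\Al$ we define on $\Al$ the derivation
$$
\delta_q(a):=i\sum_{x\in\Z}[q_x,a].
$$
One has $[\delta_p,\delta_q]=\delta_{\delta_p(q)}$. If $q=q^*$, the closure of $\delta_q$ generates a group of automorphisms $\tau^q_t$.

Fix an energy density $h=h^*\in\A_{[0,1]}$ and a one-site observable $s=s^*\in\A_{\{0\}}$ such that $[s_0+s_1,h]=0$. The choice $s=0$ is allowed. Fix also arbitrary real numbers $\beta,\mu,\lambda$. The dynamics is $\tau:=\tau^{h+\lambda s}$, and $\omega$ is the unique KMS state at inverse temperature $1$ of the group
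$$
\theta:=\tau^{\beta h+\mu s}.
$$
For $\mu=\beta\lambda$ this is the equilibrium state of $\tau$ at inverse temperature $\beta$, and for $\beta=\mu=0$ it is the trace. We identify $\A$ with its image in the GNS representation $(\HH,\Omega)$ of $\omega$ and put $\MM:=\A''$.

We call $q=q^*\in\Al$ a \emph{charge} if $\delta_q$ commutes with $\delta_h$ and $\delta_s$. In that case $\tau^q$ commutes with $\theta$ (see Section \ref{sec_tools}), so it preserves $\omega$ by uniqueness. The formula $\e^{itL_q}a\Omega:=\tau^q_t(a)\Omega$ then defines a selfadjoint operator $L_q$. The Liouvillean is $L:=L_{h+\lambda s}$.

The \emph{boost} $\Phi$ and its iterated commutators are the following derivations of $\Al$:
$$
\Phi(a):=i\sum_{x\in\Z}x\,[h_x,a],\qquad\delta_0:=\delta_h,\qquad\delta_{n+1}:=[\delta_n,\Phi].
$$
They all commute with $\delta_s$, because $\delta_s(h_x)=0$. The energy current $j:=i[h_0,h_1]$ satisfies
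\begin{equation}\label{current}
\delta_0(h_x)=j_{x-1}-j_x,
\end{equation}
and a summation by parts gives $\delta_1=\delta_j$. Whenever $\delta_n=\delta_q$ for a charge $q$, we write $L_n:=L_q$. Finally, $\Pi\in\A_{[0,1]}$ is the unitary which exchanges the two sites.

\begin{Definition}\label{def}
\begin{enumerate}
\item[(a)] $h$ has a \emph{conserved current} if $[\delta_0,\delta_1]=0$.
\item[(b)] $h$ is of \emph{Yang--Baxter type} if there is a real-analytic family of unitaries $R(u)\in\A_{[0,1]}$, $u\in\R$, with $R(0)=1$, $R'(0)=ih$ and
\begin{equation}\label{YB}
R_0(u)R_1(u+v)R_0(v)=R_1(v)R_0(u+v)R_1(u).
\end{equation}
\item[(c)] Such a family is \emph{transparent at infinity} if $R(u)$ converges, as $u\to+\infty$, to a multiple of $\Pi\,\e^{i\varphi s_0s_1}$, where $\varphi\in\R$ and either $\varphi=0$ or $s$ has integer eigenvalues.
\end{enumerate}
\end{Definition}

\begin{Theorem}\label{general}
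\begin{enumerate}
\item[(a)] If $h$ has a conserved current, then $\HH_{\rm s}(L)\subset\ker(L_1)$.
\item[(b)] If $h$ is of Yang--Baxter type, then every $\delta_n$ is the derivation of a charge, and
$$
\HH_{\rm s}(L)\subset\K:=\bigcap_{n\ge1}\ker(L_n).
$$
\item[(c)] If moreover $R$ is transparent at infinity, then $\K=\C\Omega$.
\end{enumerate}
\end{Theorem}

Up to an additive constant, the chain \eqref{XXZ} corresponds to
\begin{equation}\label{hXXZ}
h=\tfrac12\big(X_0X_1+Y_0Y_1+\Delta(Z_0Z_1-1)\big),\qquad s=Z_0.
\end{equation}
Since $\beta$ and $t$ take both signs, the Hamiltonian $-H$ is covered as well. Our main result is the following application of Theorem \ref{general}.

\begin{Theorem}\label{main}
Let $h$ and $s$ be given by \eqref{hXXZ}, and let $\beta,\mu,\lambda\in\R$.
\begin{enumerate}
\item[(a)] If $|\Delta|\le1$, then $L$ is purely absolutely continuous on $\{\Omega\}^\perp$.
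\item[(b)] If $|\Delta|>1$, then $L$ has no singular continuous spectrum, $\HH_{\rm p}(L)=\K$, and every eigenvalue of $L$ lies in $2\sqrt{\Delta^2-1}\,\Z+2\lambda\Z$.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{return}
Consider the Heisenberg chain with $|\Delta|\le1$, or any chain as in Theorem \ref{general}(c). For every $b\in\A$ and every normal state $\nu$ of $\MM$,
$$
\lim_{|t|\to\infty}\nu(\tau_t(b))=\omega(b).
$$
The system is mixing, the commutators $[a,\tau_t(b)]$ tend weakly to zero for all $a,b\in\A$, and the only time invariant elements of $\MM$ are the scalars.
\end{Corollary}

The normal states include the equilibrium states of all bounded perturbations $V=V^*\in\A$ of the Hamiltonian \cite[Sec.~5.4.1]{BR}.

\subsection{Comments and remarks}

(A) The relation $[\delta_0,\delta_1]=0$ plays the part of the ``semi-adapted'' condition of \cite{MT}, and the inclusions in Theorem \ref{general} are modelled on \cite[Thm.~2.2]{MT}. If $\omega$ is the trace, then $i\Phi$ is symmetric in $\HH$ and the analogy is very close. For $\beta\ne0$, however, $\omega\circ\Phi\ne0$ in general, and there is no evident conjugate operator. What we use instead is a square root gain: on an interval of length $r$, two applications of $\Phi$ produce an expectation of order $r$ only (Lemma \ref{boost}).

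\medskip

(B) The subspace $\K$ cannot be dropped from Theorem \ref{general}(b). The Ising interaction $h=Z_0Z_1$ is of Yang--Baxter type, with $R(u)=\e^{iuh}$. Here $j=0$ and $\K=\HH$, and indeed the dynamics $\tau^h$ is periodic. For the Heisenberg chain with $|\Delta|>1$ we expect that $\K=\C\Omega$, but we do not prove it. Mixing remains open in that range.

\medskip

(C) Corollary \ref{return} is compatible with the nonzero Drude weights of the chain \cite{ZNP}, which concern correlations summed over all sites. It says nothing about ground states, or about initial states which differ from $\omega$ at infinity. We obtain the decay rate $|t|^{-1}$ for a particular class of observables (Lemma \ref{decay}), but no rate for general ones.

%------------------------------------------------------------
\section{Proof of the main result}\label{sec_proof}
%------------------------------------------------------------

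We first recall the locality and clustering estimates that we use. The letters $C,\varepsilon$ denote positive constants which may change from line to line.

\subsection{Locality and clustering}\label{sec_tools}

We need the Lieb--Robinson bound in the following form \cite{LR}, \cite[Sec.~3]{NSY}. Consider a time-dependent Hamiltonian on a finite chain with one selfadjoint term, continuous in time, supported in each interval $[x,x+\rho]$. Let $r<r'$, and suppose that the terms whose interval meets $[-r',r']$ have norm at most $J$. Let $\gamma$ be conjugation by the propagator over a time interval of length $t$, or by its inverse. Then
\begin{equation}\label{LRb}
\dist(\gamma(a),\A_{r'})\le C(1+r)\,\e^{vJt-(r'-r)}\|a\|,\qquad a\in\A_r,
\end{equation}
where $C$ and $v$ depend only on $\rho$. No bound on the other terms is needed: one compares $\gamma$, by Duhamel's formula, with the evolution restricted to $[-r',r']$, and applies the commutator bound to the latter. By passage to the limit, \eqref{LRb} holds for the groups $\tau^q$.

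Let $\A_\infty$ be the Fr\'echet algebra of those $a\in\A$ for which all the norms
$$
\|a\|+\sup_r\,(1+r)^k\dist(a,\A_r),\qquad k\in\mathbb N,
$$
are finite. It contains $\Al$ as a dense subalgebra. Each of the derivations $\delta_q$, $\Phi$ maps $\A_r$ into some $\A_{r+\rho}$ with norm $O((1+r)^2)$. It therefore extends continuously to $\A_\infty$, where it is given by the same series. By \eqref{LRb} the maps $\tau^q_t$ are equicontinuous on $\A_\infty$ for bounded $t$. On bounded subsets of $\A_\infty$, norm convergence implies convergence in $\A_\infty$. Hence $t\mapsto\tau^q_t(a)$ is differentiable in $\A_\infty$ for $a\in\A_\infty$, and
\begin{equation}\label{diff}
\frac{\dd}{\dd t}\,\tau^q_{-t}D\tau^q_t(a)=-\tau^q_{-t}[\delta_q,D]\tau^q_t(a)
\end{equation}
for each continuous linear map $D$ of $\A_\infty$. Taking first $D=\delta_p$ and then exchanging roles with $D=\tau^q_t$, we see that commuting derivations $\delta_p,\delta_q$ generate commuting groups.

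We also use three standard facts on finite range chains. The first and the third are due to Araki \cite{A69}; see also \cite{PP} and \cite[Thm.~1.3]{Mat}. The second is in \cite[Secs.~5.3 \& 6.2]{BR}.
\begin{enumerate}
\item[(F1)] For $a\in\Al$, the function $t\mapsto\tau^q_t(a)$ has an entire extension, which is locally bounded in $\A_\infty$, and thus entire with values in $\A_\infty$.
\item[(F2)] The KMS state $\omega$ is unique and translation invariant, $\Omega$ is separating for $\MM$, and $\omega(bc)=\omega(c\,\theta_i(b))$ for $b\in\Al$, $c\in\A$.
\item[(F3)] For $a\in\A_{(-\infty,x]}$ and $b\in\A_{[x+r,\infty)}$,
$$
|\omega(ab)-\omega(a)\omega(b)|\le C\e^{-\varepsilon r}\|a\|\,\|b\|.
$$
\end{enumerate}
Let $S$ be the unitary operator $a\Omega\mapsto T(a)\Omega$. By (F3), $S^x$ converges weakly to the projection onto $\C\Omega$ as $x\to\infty$. In particular, every eigenvector of $S$ is a multiple of $\Omega$.

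\subsection{The commutator estimate}

In this subsection $h$ has a conserved current. We begin with a local form of this assumption. Let $\A^+$ be the set of local elements of $\A_{[0,\infty)}$ whose partial trace at the site $0$ vanishes.

\begin{Lemma}\label{gradient}
If $p\in\A^+$ and $\delta_p=0$, then $p=0$. Consequently there is $k\in\Al$ such that $\delta_0(j)=k_0-k_1$.
\end{Lemma}

\begin{proof}
Let $a\in\A_{\{0\}}$. The commutator $[p_x,a]$ vanishes for $x>0$, and has zero partial trace at the site $x$ for $x<0$. So the normalized partial trace of $\delta_p(a)$ over the negative sites equals $i[p,a]$. If $\delta_p=0$, then $p$ commutes with $\A_{\{0\}}$ and equals its own normalized partial trace at $0$, which is zero.

Now expand $\delta_0(j)$ in products of traceless one-site matrices. There is no constant term, since $\delta_0(j)$ is a sum of commutators. Translating each product so that its leftmost site is $0$, we get $\delta_0(j)=p+k_0-k_1$ with $p\in\A^+$ and $k\in\Al$. As $\delta_p=[\delta_0,\delta_1]=0$, we have $p=0$.
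\end{proof}

The next lemma is the usual fourth moment bound for a clustering state.

\begin{Lemma}\label{moment}
Let $y\in\A_\infty$ with $\omega(y)=0$, and let $M=\sum_{|x|\le\ell}m(x)y_x$ with $\ell\ge1$ and $|m(x)|\le1$. Then $\|M^2\Omega\|\le C\ell$, with $C$ independent of $\ell$ and $m$.
\end{Lemma}

\begin{proof}
We have $\|M^2\Omega\|^2\le\sum|\omega(y^*_{x_1}y^*_{x_2}y_{x_3}y_{x_4})|$, the sum being over $[-\ell,\ell]^4$. For a given quadruple put $g:=\max_k\min_{l\ne k}|x_k-x_l|$. With an error $O((1+g)^{-4})$, we may replace $y$ by an element of $\A_{\lfloor g/3\rfloor}$ of zero expectation. If $g\ge1$, one of the four factors is then supported at distance at least $g/3$ from the three others. These split into a group on its left and a group on its right, and two applications of (F3) bound the expectation by $C\e^{-\varepsilon g}$. Thus each term is $O((1+g)^{-4})$.

The two smallest points of the quadruple differ by at most $g$, and so do the two largest. There are therefore at most $C\ell^2(1+g)^2$ quadruples with a given $g$. Summing over $g$ gives $\|M^2\Omega\|^2\le C\ell^2$.
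\end{proof}

\begin{Lemma}\label{boost}
There is a constant $C$ such that, for all $r\ge0$ and $c\in\A_r$,
$$
|\omega(\Phi(c))|+|\omega(\Phi^2(c))|\le C(1+r)\|c\|.
$$
\end{Lemma}

\begin{proof}
Put $\ell:=r+2$. Let $f$ be the odd function on $\Z$ equal to $x$ on $[0,\ell]$, to $2\ell-x$ on $[\ell,2\ell]$, and to $0$ on $[2\ell,\infty)$. Write $f'(x):=f(x+1)-f(x)$. Set $B:=\sum_xf(x)h_x$ and $\Phi_f:=i[B,\,\cdot\,]$. Then $\Phi(c)=\Phi_f(c)$ and $\Phi^2(c)=\Phi_f^2(c)$.

By \eqref{current}, the generator of $\theta$ maps $B$ to $\beta\sum_xf'(x)j_x$. The KMS condition therefore gives, for every $a\in\A$,
\begin{equation}\label{parts}
\omega(\Phi_f(a))=\omega(aM),\qquad M:=i\big(\theta_i(B)-B\big)=\sum_xf'(x)y_x,
\end{equation}
where $y:=-\beta\int_0^1\dd w\,\theta_{iw}(j)$ belongs to $\A_\infty$ by (F1). Since $\sum_xf'(x)=0$, we may subtract a constant from $y$ so that $\omega(y)=0$. Clearly $\|M\|\le C\ell$, which proves the bound on $\omega(\Phi(c))$.

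Using \eqref{parts} twice, together with the Leibniz rule, we find
$$
\omega(\Phi_f^2(c))=\omega(\Phi_f(c)M)=\omega(cM^2)-\omega(c\,\Phi_f(M)).
$$
The first term on the right is at most $C\ell\|c\|$ in modulus, by Lemma \ref{moment}. It remains to show that $\|\Phi_f(M)\|\le C\ell$.

The derivation $\delta_0$ commutes with $\theta_t$, and by (F1) with $\theta_{iw}$ on $\Al$. Lemma \ref{gradient} thus gives $\delta_0(y)=z_0-z_1$, with $z:=-\beta\int_0^1\dd w\,\theta_{iw}(k)$. Hence
$$
\Phi_f(y_x)=f(x)(z_x-z_{x+1})+i\sum_{x'}\big(f(x')-f(x)\big)[h_{x'},y_x].
$$
As $f$ is $1$-Lipschitz, the last sum has norm at most $\sum_{x'}|x'|\,\|[h_{x'},y]\|<\infty$. These terms contribute $O(\ell)$ to $\Phi_f(M)$. After a summation by parts, the remaining contribution $\sum_xf'(x)f(x)(z_x-z_{x+1})$ is bounded by $\|z\|$ times the total variation of $ff'$. We have $|f'|\le1$ and $|f|\le\ell$, and the total variations of $f$ and $f'$ are $4\ell$ and $6$. So that of $ff'$ is at most $10\ell$.
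\end{proof}

\begin{Lemma}\label{decay}
Let $q,q'$ be charges such that $[\delta_q,\Phi]=\delta_{q'}$ and $[\delta_q,\delta_{q'}]=0$. Then for all $a,b\in\Al$ there is a constant $C$ such that
\begin{equation}\label{rate}
\big|\omega\big(a\,\tau^q_t(\delta_{q'}^2b)\big)\big|\le\frac C{1+|t|},\qquad t\in\R.
\end{equation}
Moreover $\HH_{\rm s}(L_q)\subset\ker(L_{q'})$.
\end{Lemma}

\begin{proof}
In this proof we write $\tau_t$ for $\tau^q_t$ and $\delta'$ for $\delta_{q'}$.

(i) Let $a,b\in\Al$ and $c:=a\tau_t(b)$. By \eqref{LRb} there are an integer $r_t\le C(1+|t|)$ and elements $c^{(m)}\in\A_{r_t+m}$, $m\ge0$, with $\|c-c^{(m)}\|\le C\e^{-m}$ uniformly in $t$. The series $c^{(0)}+\sum_m(c^{(m+1)}-c^{(m)})$ converges to $c$ in $\A_\infty$. Applying Lemma \ref{boost} to each term yields
\begin{equation}\label{cone}
\big|\omega\big(\Phi^l(a\tau_t(b))\big)\big|\le C(1+|t|),\qquad l=1,2.
\end{equation}

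(ii) Since $\delta'$ commutes with $\tau_t$, formula \eqref{diff} gives $\Phi\tau_t=\tau_t(\Phi-t\delta')$ on $\A_\infty$. By the Leibniz rule,
$$
t\,a\tau_t(\delta'b)=\Phi(a)\tau_t(b)+a\tau_t(\Phi b)-\Phi\big(a\tau_t(b)\big).
$$
Replace $b$ by $\delta'b$, multiply by $t$, and use the same identity once more inside the last term. The result is
\begin{align*}
t^2a\tau_t(\delta'^2b)={}&t\,\Phi(a)\tau_t(\delta'b)+t\,a\tau_t(\Phi\delta'b)\\
&-\Phi\big(\Phi(a)\tau_t(b)+a\tau_t(\Phi b)\big)+\Phi^2\big(a\tau_t(b)\big).
\end{align*}
The first line on the right has norm $O(|t|)$. The second has expectation $O(1+|t|)$ by \eqref{cone}. This proves \eqref{rate} for $|t|\ge1$, and the bound is trivial for $|t|\le1$.

(iii) Take $a=(\delta'^2b)^*$ in \eqref{rate}. The spectral measure of $L_q$ in the vector $(\delta'^2b)\Omega$ has a square integrable Fourier transform, so this vector belongs to $\HH_{\rm ac}(L_q)$. Let $\xi\in\HH_{\rm s}(L_q)$. Then $\langle\xi,(\delta'^2b)\Omega\rangle=0$ for all $b\in\Al$, and by continuity for all $b\in\A_\infty$. For $b\in\Al$, the bounded function $t\mapsto\langle\xi,\tau^{q'}_t(b)\Omega\rangle$ thus has zero second derivative, and is constant. This means that $\e^{-itL_{q'}}\xi=\xi$ for all $t$.
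\end{proof}

\subsection{Summing the iterated commutators}\label{sec_stair}

In this subsection $h$ is of Yang--Baxter type. For $m\le n$ we put
$$
W_{m,n}(u):=R_m(u)R_{m+1}(u)\cdots R_n(u).
$$
Write $W=W_{m,n}$, and let $W^{(x)}$ be the same product with $R_x$ replaced by its derivative, so that $W'=\sum_xW^{(x)}$. Differentiating \eqref{YB} with respect to $v$ at $v=0$ gives Sutherland's equation \cite{Sut}
$$
R_0R_1'-R_0'R_1=i(h_1R_0R_1-R_0R_1h_0).
$$
Now $h_{x+1}$ commutes with $R_y$ for $y\le x-1$, and $h_x$ commutes with $R_y$ for $y\ge x+2$. Therefore
$$
W^{(x+1)}-W^{(x)}=i(h_{x+1}W-Wh_x),\qquad m\le x<n.
$$
We multiply by $x+1$ and sum over $x$. The left side becomes $(n+1)W^{(n)}-mW^{(m)}-W'$. In terms of the selfadjoint elements $g:=-iR'R^{-1}$ and $\tilde g:=-iR^{-1}R'$, we obtain
\begin{equation}\label{ode}
W'=-iB^{\rm l}W+iWB^{\rm r},
\end{equation}
where
$$
B^{\rm l}(u):=m\,g_m(u)+\sum_{x=m+1}^nxh_x,\qquad
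B^{\rm r}(u):=\sum_{x=m}^{n-1}(x+1)h_x+(n+1)\tilde g_n(u).
$$

\begin{Lemma}\label{analytic}
For $a\in\Al$ and $u\in\R$ the norm limit
$$
\alpha_u(a):=\lim_{N\to\infty}W_{-N,N}(u)\,a\,W_{-N,N}(u)^{-1}
$$
exists. The convergence is locally uniform in a complex neighbourhood of $\R$, so that $u\mapsto\alpha_u(a)$ is real-analytic.
\end{Lemma}

\begin{proof}
Let $a\in\A_r$ with $r\ge1$, and write $a^{[N]}(u)$ for the expression under the limit. The factors $R_x$ with $x>r$ commute with $a$. For $N\ge r$ we thus have $a^{[N+1]}=R_{-N-1}\,a^{[N]}R_{-N-1}^{-1}$. Since $R_{-N-1}$ commutes with $\A_{N-1}$, we get for real $u$
\begin{equation}\label{step}
\|a^{[N+1]}-a^{[N]}\|\le2\dist(a^{[N]},\A_{N-1}).
\end{equation}

Fix $u_0>0$ and let $|u|\le u_0$. By \eqref{ode}, $W=U^{\rm l}(U^{\rm r})^{-1}$, where $U^{\rm l}$ and $U^{\rm r}$ are the propagators from time $0$ to time $u$ of $B^{\rm l}$ and $B^{\rm r}$. These are nearest neighbour Hamiltonians. Their terms on the bond $[x,x+1]$ have norm at most $J_0(1+|x|)$, with $J_0$ independent of $N$. Choose an integer $p\ge\max(1,8vJ_0u_0)$ and cut both evolutions into $p$ equal pieces. Then $\Ad W$ is a product of $2p$ automorphisms $\gamma$. For any $\ell\ge1$, the bound \eqref{LRb} applies to each of them with radii $\ell$ and $2\ell$, with $J=4J_0\ell$, and with $vJt\le\ell/2$. Approximating an arbitrary $c\in\A$ by a nearest element of $\A_\ell$, we deduce that
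$$
\dist(\gamma(c),\A_{2\ell})\le\dist(c,\A_\ell)+C\e^{-\ell/3}\|c\|.
$$
We iterate this $2p$ times, starting from $\ell=\lfloor4^{-p}(N-1)\rfloor$, which exceeds $r$ for large $N$. Together with \eqref{step}, this shows that $D_N(u):=a^{[N+1]}(u)-a^{[N]}(u)$ satisfies
$$
\|D_N(u)\|\le C\e^{-\varepsilon N},\qquad-u_0\le u\le u_0.
$$

Take now a small closed disc centred at a point of $(-u_0,u_0)$, on which $R$ and $R^{-1}$ are holomorphic. There $\|D_N\|\le C\e^{C_1N}$ for some $C_1$. As $\log\|D_N\|$ is subharmonic, on each of the two half-discs we have
$$
\|D_N(u)\|\le C\exp\big(-\varepsilon N\varpi(u)+C_1N(1-\varpi(u))\big),
$$
where $\varpi$ is the harmonic measure of the real diameter. Since $\varpi(u)\to1$ at the centre, the series $\sum_ND_N$ converges uniformly in a smaller disc.
\end{proof}

The algebraic content of the next lemma is classical \cite{Tet,SW,Tha}. We include the proof because we need the link with $\alpha_u$.

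\begin{Lemma}\label{hierarchy}
The derivations $\delta_n$ commute with each other, and each of them is the derivation of a charge. The Taylor series $\hat\alpha$ of $\alpha_u$ at $u=0$ is a formal power series of linear maps of $\Al$. It commutes with $\delta_0$ and satisfies
\begin{equation}\label{taylor}
\hat\alpha'=\Big(\sum_{n\ge0}\frac{u^n}{n!}\,\delta_n\Big)\hat\alpha.
\end{equation}
\end{Lemma}

\begin{proof}
The Taylor series of $\Ad R_x(u)$ starts with the identity. Its other coefficients annihilate the observables supported outside $[x,x+1]$, and enlarge any other support by at most one site. Hence, for $a\in\A_r$, the coefficient of $u^l$ in $\Ad W_{m,n}(u)(a)$ lies in $\A_{r+l}$, and it is independent of $m,n$ once $-m$ and $n$ are large. By Lemma \ref{analytic} it is the corresponding coefficient of $\alpha_u(a)$. Thus $\hat\alpha$ acts on $\Al$ and commutes with $T$. Its constant term is the identity, so it is invertible.

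For a fixed local observable and a fixed order in $u$, the boundary terms in \eqref{ode} do not contribute when $-m$ and $n$ are large. Therefore
\begin{equation}\label{formal}
\hat\alpha'=-\Phi\hat\alpha+\hat\alpha(\Phi+\delta_0).
\end{equation}
We conjugate this identity by $T$, use $T\Phi T^{-1}=\Phi-\delta_0$, and subtract the result from \eqref{formal}. This gives $\hat\alpha\delta_0=\delta_0\hat\alpha$. The formal solution of \eqref{formal} is $\hat\alpha=\e^{-u\Phi}\e^{u(\Phi+\delta_0)}$, whence
$$
\hat\alpha'\hat\alpha^{-1}=\e^{-u\Phi}\delta_0\,\e^{u\Phi}=\sum_{n\ge0}\frac{u^n}{n!}\,\delta_n.
$$
This is \eqref{taylor}, and it shows that $[\delta_0,\delta_n]=0$ for all $n$. The Jacobi identity
$$
[[\delta_l,\delta_n],\Phi]=[\delta_{l+1},\delta_n]+[\delta_l,\delta_{n+1}]
$$
then gives $[\delta_l,\delta_n]=0$ for all $n$, by induction on $l$.

Finally, $W'W^{-1}=i\sum_{x=m}^n\Ad(R_m\cdots R_{x-1})(g_x)$. The coefficient of $u^l/l!$ in the term of index $x$ is selfadjoint, is supported in $[x-l,x+1]$, and does not depend on $m$ for $m\le x-l$. For such $m$ it is therefore the translate $q^{(l)}_x$ of a fixed selfadjoint $q^{(l)}\in\Al$. It follows that $\hat\alpha'\hat\alpha^{-1}=\sum_l\frac{u^l}{l!}\delta_{q^{(l)}}$. Hence $\delta_l=\delta_{q^{(l)}}$, and $q^{(l)}$ is a charge.
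\end{proof}

In particular $h$ has a conserved current, and the subspace $\K$ is well defined. The orthogonal projection $P$ onto $\K$ commutes with $S$, $\e^{itL_0}$ and $\e^{itL_s}$.

\begin{Lemma}\label{onK}
For all $a\in\Al$ and $u\in\R$ one has $P\alpha_u(a)\Omega=\e^{iuL_0}Pa\Omega$.
\end{Lemma}

\begin{proof}
Let $\xi\in\K$ and $\psi(c):=\langle\xi,c\,\Omega\rangle$. Then $\psi\circ\delta_n=0$ on $\Al$ for $n\ge1$. By Lemma \ref{hierarchy},
$$
\psi\circ\hat\alpha'=\psi\circ\delta_0\hat\alpha=\psi\circ\hat\alpha\delta_0.
$$
So the $l$-th derivative of $u\mapsto\psi(\alpha_u(a))$ at $0$ is $\psi(\delta_0^la)$. The function $u\mapsto\psi(\tau^h_u(a))$ has the same derivatives. Both functions are real-analytic on $\R$, by Lemma \ref{analytic} and (F1), so they coincide.
\end{proof}

\subsection{Proof of Theorems \ref{general} and \ref{main}}

\begin{proof}[Proof of Theorem \ref{general}]
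Part (a) is Lemma \ref{decay} with $q=h+\lambda s$ and $q'=j$. In case (b), Lemma \ref{hierarchy} allows us to apply Lemma \ref{decay} to each pair $(q^{(n)},q^{(n+1)})$ as well. This gives
$$
\HH_{\rm s}(L)\subset\ker(L_1)\subset\HH_{\rm s}(L_1)\subset\ker(L_2)\subset\HH_{\rm s}(L_2)\subset\cdots,
$$
which proves (b). We prove (c) in three steps. If $\varphi\ne0$, we call $a\in\Al$ \emph{neutral} when $\delta_s(a)=0$. If $\varphi=0$, every $a\in\Al$ is called neutral.

(i) We claim that $\alpha_u(a)\to T(a)$ in norm as $u\to+\infty$, for each neutral $a\in\A_r$. Moving all the transpositions to the left, we see that $W_{-r,r}(u)$ converges to a multiple of
$$
\Pi_{-r}\cdots\Pi_r\,\exp\Big(i\varphi\,s_{r+1}\sum_{x=-r}^rs_x\Big).
$$
The exponential commutes with $a$, and conjugation by $\Pi_{-r}\cdots\Pi_r$ maps $a$ to $T(a)$. Furthermore $T(a)\in\A_{[-r+1,r+1]}$ commutes with all the unitaries $R_x(u)$, $x<-r$. Therefore
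$$
\|\alpha_u(a)-T(a)\|=\|\Ad W_{-r,r}(u)(a)-T(a)\|\longrightarrow0.
$$

(ii) Let $\HH_0$ be the closure of the set of vectors $a\Omega$ with $a$ neutral. By (i) and Lemma \ref{onK}, $\e^{iuL_0}P\xi\to SP\xi$ for every $\xi\in\HH_0$. Let $\xi\in\K\cap\HH_0$, so that $\e^{iuL_0}\xi\to S\xi$. For each $t$,
$$
\|\e^{itL_0}\xi-\xi\|=\|\e^{i(u+t)L_0}\xi-\e^{iuL_0}\xi\|\longrightarrow0\qquad(u\to+\infty).
$$
Thus $\xi$ is fixed by $\e^{itL_0}$, and then $S\xi=\xi$. We conclude that
\begin{equation}\label{neutral}
\K\cap\HH_0=\C\Omega.
\end{equation}
If $\varphi=0$, then $\HH_0=\HH$ and the proof is complete.

(iii) Suppose that $\varphi\ne0$. The group $\tau^s$ is then $2\pi$-periodic and preserves supports. Averaging over it shows that $\HH_0=\ker(L_s)$. Let $G$ be the group generated by the unitaries $\e^{itL_n}$, $n\ge1$, $t\in\R$, and let $\NN:=\MM\cap G'$. This von Neumann algebra is invariant under $\Ad S$ and $\Ad\e^{itL_s}$.

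We check that $\NN\Omega$ is dense in $\K$. For $a\in\MM$, the mean ergodic theorem shows that $Pa\Omega$ is a limit of convex combinations of the vectors $UaU^*\Omega$, $U\in G$. Let $a'\in\MM$ be a weak limit point of the corresponding combinations of the operators $UaU^*$. Then $a'\Omega=Pa\Omega$ is $G$-invariant. As $\Omega$ is separating, $a'\in\NN$.

By Fourier expansion, $\K$ is thus the closed span of the vectors $c\,\Omega$, where $c\in\NN$ is nonzero and $\e^{itL_s}c\,\e^{-itL_s}=\e^{imt}c$ for some $m\in\Z$. For such $c$, the operators $cc^*$ and $c^*ScS^*$ belong to $\NN$ and commute with $\e^{itL_s}$. They map $\Omega$ into $\K\cap\HH_0$, so they are scalars by \eqref{neutral} and (F2). Since $cc^*\ne0$, the identity
$$
(cc^*)\,ScS^*=c\,(c^*ScS^*)
$$
shows that $ScS^*$ is a multiple of $c$. Hence $c\,\Omega$ is an eigenvector of $S$, and lies in $\C\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
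Put $E:=\frac12(1-Z_0Z_1)$ and $F:=\frac12(X_0X_1+Y_0Y_1)$. Then $E$ is a projection, $F^2=E$, $EF=FE=F$, $\Pi=1-E+F$ and $h=F-\Delta E$. Let $w$ solve $w''=(1-\Delta^2)w$ with $w(0)=0$ and $w'(0)=1$, and define
$$
R(u):=1-E+\frac{E+iw(u)F}{w'(u)+i\Delta w(u)}.
$$
Since $w'^2+\Delta^2w^2=1+w^2$, this is a real-analytic family of unitaries. It satisfies $R(0)=1$ and $R'(0)=ih$. For $\Delta=\cos\eta\in(-1,1)$, the matrix $\Pi R(u)$ is a scalar multiple of the symmetric six-vertex matrix with weights
$$
\sin(\eta+iu\sin\eta),\qquad\sin(iu\sin\eta),\qquad\sin\eta,
$$
and \eqref{YB} is its Yang--Baxter equation \cite[Ch.~9]{Bax}. After clearing denominators, both sides of \eqref{YB} are entire in $\Delta$. So $h$ is of Yang--Baxter type for every real $\Delta$.

(a) Let $\Delta=\cos\eta$ with $\eta\in[0,\pi]$. Then $w(u)=\sinh(u\sin\eta)/\sin\eta$, which is read as $w(u)=u$ at the endpoints. As $u\to+\infty$ we have $w\to\infty$ and $w'/w\to\sin\eta$. Consequently
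$$
R(u)\longrightarrow1-E+\e^{i\eta}F=\e^{i\eta/2}\,\Pi\,\e^{-i\eta Z_0Z_1/2}.
$$
The family is transparent at infinity, and Theorem \ref{general} gives $\HH_{\rm s}(L)=\C\Omega$.

(b) Let $\kappa:=\sqrt{\Delta^2-1}$, so that $w(u)=\sin(\kappa u)/\kappa$. At $u=\pi/\kappa$ we find $R=Z_0Z_1$ and $W_{-N,N}=Z_{-N}Z_{N+1}$. Hence $\alpha_{\pi/\kappa}$ is the identity, and $\e^{i\pi L_0/\kappa}=1$ on $\K$ by Lemma \ref{onK}. We also have $\e^{i\pi L_s}=1$ and $\e^{itL}=\e^{itL_0}\e^{it\lambda L_s}$, with commuting factors. The restriction of $L$ to $\K$ is therefore pure point, with eigenvalues in $2\kappa\Z+2\lambda\Z$. As $\HH_{\rm s}(L)\subset\K$, the claim follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{return}]
By the Riemann--Lebesgue lemma, $\e^{itL}$ converges weakly to the projection onto $\C\Omega$. For $b\in\A$ and $c\in\MM'$ we get
$$
\tau_t(b)c\,\Omega=c\,\e^{itL}b\Omega\longrightarrow\omega(b)\,c\,\Omega\quad\text{weakly}.
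$$
The set $\MM'\Omega$ is dense, because $\Omega$ is separating. So $\tau_t(b)\to\omega(b)1$ in the weak operator topology, and, by boundedness, $\sigma$-weakly. This gives the convergence of normal states, the mixing property and the statement on commutators. If $a\in\MM$ is time invariant, then $a\Omega\in\ker(L)=\C\Omega$, so $a$ is a scalar.
\end{proof}

%------------------------------------------------------------
\section{Examples}\label{sec_ex}
%------------------------------------------------------------

\subsection{Exchange chains}

Let $d\ge2$ be arbitrary and let $h:=\Pi-1$. This is the $SU(d)$-invariant Heisenberg chain. For $d=3$ it is, up to a constant, the spin-one chain with density $\mathbf S_0\cdot\mathbf S_1+(\mathbf S_0\cdot\mathbf S_1)^2$. Every selfadjoint one-site matrix $s$ satisfies $[s_0+s_1,h]=0$.

\begin{Corollary}
For $h=\Pi-1$, any $s$ and any $\beta,\mu,\lambda\in\R$, the Liouvillean is purely absolutely continuous on $\{\Omega\}^\perp$, and the conclusions of Corollary \ref{return} hold.
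\end{Corollary}

\begin{proof}
Take Yang's solution $R(u):=(1+iu\Pi)/(1+iu)$. It is unitary and $R'(0)=ih$. Equation \eqref{YB} follows from $\Pi^2=1$ and $\Pi_0\Pi_1\Pi_0=\Pi_1\Pi_0\Pi_1$. Since $R(u)\to\Pi$, Theorem \ref{general}(c) applies with $\varphi=0$.
\end{proof}

\subsection{The XYZ chain}

Part (a) of Theorem \ref{general} gives some information even when the kernels cannot be computed.

\begin{Proposition}\label{line}
If $h$ has a conserved current and $\delta_1\ne0$, then $\HH_{\rm ac}(L)\ne\{0\}$ and $\sigma(L)=\R$.
\end{Proposition}

\begin{proof}
As $\Omega$ is separating, $L_1\ne0$. Theorem \ref{general}(a) then gives $\HH_{\rm s}(L)\ne\HH$. In particular $\sigma(L)$ has positive Lebesgue measure, and it suffices to recall why it is a closed subgroup of $\R$.

Again because $\Omega$ is separating, a real number lies in $\sigma(L)$ if and only if each of its neighbourhoods contains the Arveson spectrum, with respect to $\tau$, of a nonzero element of $\A$. Suppose that $a,b\ne0$ have Arveson spectra in compact intervals $I,I'$. Then $a^*$ has spectrum in $-I$, and $ab_x$ has spectrum in $I+I'$. Finally $ab_x\ne0$ for large $x$, since $\|ab_x\Omega\|\to\|a\Omega\|\,\|b\Omega\|$ by (F3).
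\end{proof}

Consider $h=J_1X_0X_1+J_2Y_0Y_1+J_3Z_0Z_1$, with $s=0$, or with $s=Z_0$ if $J_1=J_2$. The energy current of this chain is conserved \cite{Lus,SW}. If at least two couplings are nonzero, then $j$ is a nonzero combination of products of three Pauli matrices at the sites $0,1,2$. Thus $j\in\A^+$, and $\delta_1\ne0$ by Lemma \ref{gradient}. Proposition \ref{line} therefore applies to every XYZ chain which is not of Ising type. In particular, the Liouvillean in Theorem \ref{main} has spectrum $\R$ and a nonzero absolutely continuous part for all values of $\Delta$.

\end{document}
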